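\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\C{{\mathbb{C}}}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\EE{{\mathcal{E}}}
\DeclareMathOperator{\Tr}{Tr}

\title[A Balian--Low principle for a random network]{A Balian--Low Principle for the Chalker--Coddington Network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Chalker--Coddington network model of the quantum Hall transition is delocalized at its self--dual point. The mean square displacement after $n$ steps exceeds a constant times $n/\log\log n$ for infinitely many $n$, which is the conjectured diffusive rate up to the iterated logarithm. We also prove that the localization length diverges at least as a power when the self--dual point is approached. These results are derived from a Balian--Low type theorem, which shows that the logarithm of the evolution operator fails to have one Sobolev derivative and quantifies this failure scale by scale.
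\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Call the unit squares in $[0,1]^2+2\Z^2$ \textit{positive} and those in $[-1,0]^2+2\Z^2$ \textit{negative}. Let $\pi_+$ move each point of $\Z^2$ one step counterclockwise around its positive square, and let $\pi_-$ move it one step clockwise around its negative square. Define $S_\pm$ on $\ell^2(\Z^2)$ by $S_\pm\delta_x=\delta_{\pi_\pm(x)}$. Given $0\le\varphi\le\pi/2$, the \textit{Chalker--Coddington network} is the random unitary operator
\[
U=DS,\qquad S=\cos\varphi\, S_++i\sin\varphi\, S_-,
\]
where $D$ is multiplication by independent phases $D(x)$, each uniformly distributed on the unit circle. We write $Y(y,x)$ for the matrix entries of an operator $Y$, and measure the spreading of a wave packet by
\[
P_n(r)=\sum_{|y|\ge r}\E|U^n(y,0)|^2,\qquad M_q(n)=\sum_{y\in\Z^2}|y|^q\,\E|U^n(y,0)|^2 .
\]

The network was introduced in \cite{CC} and is the standard model for the transition between two plateaus of the integer quantum Hall effect, see the review \cite{KOK}. A reflection of the plane interchanges $S_+$ and $S_-$, and so $\varphi=\pi/4$ is called the \textit{self--dual point}. On numerical grounds, J.~T.~Chalker and P.~D.~Coddington conjectured that the localization length diverges at this point. The motion at the transition is expected to be diffusive, that is, $M_2(n)\asymp n$ \cite{CD,KOK}.

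The rigorous theory of the model is due to J.~Asch, O.~Bourget and A.~Joye. They proved localization on cylinders \cite{ABJ1} and, when $\varphi$ is close to $0$ or $\pi/2$, dynamical localization in the plane \cite{ABJ2}. They also proved that a current flows along an interface between regions of opposite chirality \cite{ABJ3}. To our knowledge it has remained open whether the homogeneous network is delocalized for any value of $\varphi$.

We show that it is delocalized at $\varphi=\pi/4$. We first prove an uncertainty principle for the logarithm of $U$, at the critical Sobolev exponent. We then convert this principle into lower bounds for the moments $M_q(n)$ and for the localization length.

\subsection{Restrictions on the regularity of the logarithm}

Let $A=\arg U$, where $\arg$ takes values in $(-\pi,\pi]$. Thus $A$ is self--adjoint, $\|A\|\le\pi$ and $U=e^{iA}$. Put
\begin{equation}\label{eq:seminorm}
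\|A\|_{\dot H^1}^2=\sum_{y\in\Z^2}|y|^2\,\E|A(y,0)|^2,\qquad \EE(r)=r^2\sum_{|y|\ge r}\E|A(y,0)|^2 .
\end{equation}
The first quantity is the noncommutative Sobolev seminorm used by J.~Bellissard, A.~van Elst and H.~Schulz--Baldes \cite{BES}. If $D$ were periodic, then $A$ would be a matrix valued Fourier multiplier and this seminorm would measure one derivative of its symbol. Since $\|A\|_{\dot H^1}^2\asymp\sum_{j\ge0}\EE(2^j)$, the number $\EE(r)$ is the share of the seminorm that belongs to the scale $r$.

\begin{theorem}\label{thm:BL}
Let $\varphi=\pi/4$. There exists $c>0$ such that, for all large $R$,
\begin{equation}\label{eq:BL}
\sum_{R\le 2^j\le R(\log R)^5}\EE(2^j)\ge c .
\end{equation}
In particular, $\|A\|_{\dot H^1}=\infty$.
\end{theorem}

The plan of the proof is taken from the work of S.~Nitzan, M.~Northington and A.~M.~Powell \cite{N} on endpoint Balian--Low theorems (see also \cite{NO}). There, topology forces the Zak transform to have a zero. Testing a multiplier inequality on a small cube around this zero shows that every small ball around it carries a fixed amount of the critical Sobolev seminorm, which is impossible if the seminorm is finite. A random operator has no symbol, so we test on the dual side, using functions that vary on discs of large radius. The role of the forced zero is played by a determinant that is forced to be negative.

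\begin{remark}
Several other ingredients have earlier sources. The local sign of Section \ref{sec:proof} is a variant of the Exel--Loring invariant \cite{EL} and of the Bott index \cite{LH}. It is modeled on the winding number that separates the phases of a periodically driven system \cite{RLBL,TBRRL}. Self--duality was used to rule out a noncritical phase by T.~E.~Harris in percolation \cite{H}, and the corresponding physical argument for disordered insulators appears in \cite{FHEA}. Lemma \ref{lem:local} uses a dyadic decomposition of Rademacher--Menshov type, and Lemma \ref{lem:bridge} adapts the bridge argument for self--avoiding walks \cite{MS}.
\end{remark}

\subsection{Applications to transport}

\subsubsection{Moments of the position}

Lower bounds on transport are known for some random Hamiltonians with a Hall transition. In \cite{BES} it is shown that a localization length must diverge at some energy, without a rate. For the random Landau Hamiltonian, F.~Germinet, A.~Klein and J.~H.~Schenker \cite{GKS} bound the time averaged moment of order $q$ from below by a multiple of $T^{q/4-6}$. This gives growth only for large $q$. See \cite{PRR} for recent work on Chern insulators. For the network we obtain a nearly diffusive bound on the second moment itself.

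\begin{theorem}\label{thm:msd}
Let $\varphi=\pi/4$. There exists $c>0$ such that, for all large $T$,
\[
\sum_{T\le n\le T^3}\frac{M_2(n)}{n^2}\ge c\,\frac{\log T}{\log\log T}.
\]
In particular, each such interval $[T,T^3]$ contains an integer $n$ with
\[
M_2(n)\ge \frac{c}{3}\,\frac{n}{\log\log n}.
\]
\end{theorem}

The next result holds at all large times, and reaches down to the first moment.

\begin{theorem}\label{thm:moments}
Let $\varphi=\pi/4$ and $q>1$. There exist $c,c_q>0$ such that, for all large $N$,
\[
\frac1N\sum_{n=1}^N M_1(n)\ge c\,\frac{\log N}{\log\log N},\qquad
\frac1N\sum_{n=1}^N M_q(n)\ge c_q\left(\frac{\sqrt N}{(\log N)^6}\right)^{q-1}.
\]
\end{theorem}

As in the classical Balian--Low theorem, there is a consequence for bases: the network has no well localized basis of eigenfunctions.

\begin{corollary}\label{cor:eigen}
Let $\varphi=\pi/4$. If $U$ almost surely has pure point spectrum, with eigenprojections $E_\lambda$, then
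\[
\E\sum_{\lambda}\sum_{y\in\Z^2}|y|\,|E_\lambda(y,0)|^2=\infty .
\]
\end{corollary}

\subsubsection{The localization length}

Define $\xi(\varphi)\in[0,\infty]$ by
\[
\frac1{\xi(\varphi)}=\sup\Big\{\gamma\ge0:\ \sup_{n\ge1,\,r\ge0}e^{\gamma r}P_n(r)<\infty\Big\}.
\]
By \cite{ABJ2}, this length is finite when $\varphi$ is close to $0$ or $\pi/2$.

\begin{theorem}\label{thm:xi}
We have $\xi(\pi/4)=\infty$. Moreover, there exists $c>0$ such that, whenever $\varepsilon=|\varphi-\pi/4|$ is positive and small,
\[
\xi(\varphi)\ge c\,\varepsilon^{-1/2}\big(\log (1/\varepsilon)\big)^{-7}.
\]
\end{theorem}

Theorem \ref{thm:xi} proves the conjectured divergence, for the length $\xi$ defined above. It does not determine the critical exponent, whose numerical value is about $2.5$. We also prove no upper bound on $M_2(n)$. These questions are discussed in Section \ref{sec:open}.

\subsection{Outline of the paper}

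Section \ref{sec:sobolev} shows how $\EE(r)$ controls the commutators of $A$ and the dependence of $A$ on distant phases. In Section \ref{sec:proof} we construct the local sign and prove Theorem \ref{thm:BL}. Theorems \ref{thm:msd} and \ref{thm:moments} and Corollary \ref{cor:eigen} are proved in Section \ref{sec:moments}, and Theorem \ref{thm:xi} in Section \ref{sec:length}. Section \ref{sec:open} lists open problems.

\section{Sobolev estimates for the network}\label{sec:sobolev}

The results of this section hold for every $\varphi$.

\subsection{Notations}

The open disc of radius $r$ centered at $a\in\R^2$ is denoted by $B_r(a)$. Multiplication by the indicator of a set $F$ is denoted by $\chi_F$, and $\chi^\perp=1-\chi$. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. An operator $Y$ on $\ell^2(\Z^2)$ acts on $\ell^2(\Z^2;\C^2)$ as $Y\otimes1$. A number is \textit{dyadic} if it is an integer power of $2$. The symbol $\lesssim$ hides an absolute constant. For the basic properties of Fredholm determinants we refer to \cite{S}.

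A unit lattice square which is neither positive nor negative is called a \textit{node}. The corners of a node can be listed in clockwise order as $x,y,x',y'$, so that
\begin{equation}\label{eq:node}
\pi_+(x)=\pi_-(x')=y,\qquad \pi_+(x')=\pi_-(x)=y'.
\end{equation}
The pairs $\{x,x'\}$ partition $\Z^2$, and so do the pairs $\{y,y'\}$. Hence $S$ is the direct sum, over all nodes, of the unitary matrices
\begin{equation}\label{eq:block}
\begin{pmatrix}\cos\varphi& i\sin\varphi\\ i\sin\varphi&\cos\varphi\end{pmatrix}:\ \mathrm{span}(\delta_x,\delta_{x'})\to\mathrm{span}(\delta_y,\delta_{y'}).
\end{equation}

\subsection{Symmetries and tails}

The law of $U$ is invariant under translations by $2\Z^2$ and under quarter turns about the center of a positive or negative square. These maps act transitively on $\Z^2$. Setting $P_{-n}=P_n$, we therefore have
\begin{equation}\label{eq:stationary}
\sum_{|y-x|\ge r}\E|U^n(y,x)|^2=P_n(r),\qquad x\in\Z^2,\ n\in\Z .
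\end{equation}
For $n<0$, note that the left side does not depend on $x$, sum it over a large disc, and use $|U^n(y,x)|=|U^{-n}(x,y)|$. Each step has length one, so $P_n(r)=0$ for $|n|<r$.

The law of $U$ is also invariant under $U\mapsto zU$ for $|z|=1$. Since $U$ has at most countably many eigenvalues, it follows that almost surely $-1$ is not one of them.

For $\Omega\subset\Z^2$, let $U_\Omega$ be obtained from $U$ by replacing the phases outside $\Omega$ with independent copies. Put $A_\Omega=\arg U_\Omega$ and
\[
v(x,\Omega)=\E\|(A-A_\Omega)\delta_x\|^2 .
\]
This is twice the mean conditional variance of $A\delta_x$ given the phases in $\Omega$, and so it decreases as $\Omega$ grows. By symmetry, $v(\Lambda):=v(x,B_\Lambda(x))$ does not depend on $x\in\Z^2$.

\begin{lemma}\label{lem:parseval}
For $r>0$, $x\in\Z^2$ and $\Omega\subset\Z^2$,
\[
\EE(r)=2r^2\sum_{n\ge r}\frac{P_n(r)}{n^2},\qquad
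v(x,\Omega)=\sum_{n\ne0}\frac{\E\|(U^n-U_\Omega^n)\delta_x\|^2}{n^2}.
\]
\end{lemma}

\begin{proof}
The function $\arg z$ on the unit circle has mean zero, and its $n$th Fourier coefficient is $i(-1)^n/n$ for $n\neq0$. By the spectral theorem, the vector valued function $z\mapsto\arg(zU)\delta_x$ has mean zero and Fourier coefficients $i(-1)^nn^{-1}U^n\delta_x$. The pair $(zU,zU_\Omega)$ has the same law as $(U,U_\Omega)$. Both identities now follow by averaging over $z$ and applying Parseval's equality.
\end{proof}

The next lemma replaces the triangle inequality for the increments of a random walk.

\begin{lemma}\label{lem:triangle}
For $n,j\in\Z$ and $w\ge1$ we have $P_n(4w)\lesssim P_{n+j}(w)+P_j(w)$.
\end{lemma}

\begin{proof}
Let $\chi_k$ be the indicator of $B_{kw}(0)$. Insert $\chi_2+\chi_2^\perp$ between the factors of $U^n=U^{n+j}U^{-j}$ to get
\[
\|\chi_3^\perp U^n\chi_1\|_2\le\|\chi_3^\perp U^{n+j}\chi_2\|_2+\|\chi_2^\perp U^{-j}\chi_1\|_2 .
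\]
By \eqref{eq:stationary}, the mean square of the left side is $\gtrsim w^2P_n(4w)$, and the mean square of the right side is $\lesssim w^2(P_{n+j}(w)+P_j(w))$.
\end{proof}

\subsection{Commutators with Lipschitz functions}

Given $0<\eta<1$, $\rho\ge1/\eta$ and $a\in\R^2$, let $G(a,\rho)$ be the event that
\[
\sum_{x\in B_{4\rho}(a)}\ \sum_{|y-x|\ge\eta\rho}|A(y,x)|^2\le\eta^2 .
\]
By symmetry and Markov's inequality,
\begin{equation}\label{eq:markov}
\P\big(G(a,\rho)^c\big)\lesssim\eta^{-4}\EE(\eta\rho).
\end{equation}

\begin{lemma}\label{lem:comm}
On the event $G(a,\rho)$ we have $\|[A,f]\|\lesssim(1+K)\eta$ for every scalar or $2\times2$ matrix valued function $f$ on $\R^2$ which is bounded by $1$, has Lipschitz constant at most $K/\rho$, and is constant outside $B_{4\rho}(a)$.
\end{lemma}

\begin{proof}
Partition the plane into squares $Q_j=\eta\rho\,(j+[0,1)^2)$, $j\in\Z^2$, and write $A=A_{\rm near}+A_{\rm far}$, where
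\[
A_{\rm near}=\sum_{k\in\{-1,0,1\}^2}\ \sum_{j\in\Z^2}\chi_{Q_{j+k}}A\chi_{Q_j}.
\]
For fixed $k$, the inner sum is a direct sum of blocks of norm at most $\pi$. On $Q_j\cup Q_{j+k}$ the function $f$ differs by $O(K\eta)$ from a constant, and constants commute with these blocks. Hence $\|[A_{\rm near},f]\|\lesssim K\eta$.

The operator $A_{\rm far}$ is self--adjoint. Its nonzero entries are entries $A(y,x)$ with $|y-x|\ge\eta\rho$, so $\|A_{\rm far}\chi_{B_{4\rho}(a)}\|_2\le\eta$. Subtracting from $f$ its value at infinity, we find that $\|[A_{\rm far},f]\|\le4\eta$.
\end{proof}

\subsection{Dependence on distant phases}

A small tail for $A$ does not obviously make $A$ a local function of the phases, since a wave could travel far and then return. The following lemma shows that such excursions cost only logarithmic factors.

\begin{lemma}\label{lem:local}
If $\Lambda$ is large and $1\le w\le\Lambda/(\log\Lambda)^2$, then
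\[
v(\Lambda)\lesssim\frac{\log\Lambda}{w^2}\,\EE(w)+\Lambda^{-3}.
\]
\end{lemma}

\begin{proof}
Put $L=\Lambda/3$, $\Omega=B_{2L}(0)$ and $\widetilde U=U_\Omega$, and let $m$ satisfy $2^{m-1}<L^3\le2^m$. For $0\le k\le m+1$, let $\chi_k$ be the indicator of $B_{2L-4kw}(0)$. Since $\Lambda$ is large, all of these discs contain $B_L(0)$. Define
\[
\ell_k=\max_{|n|\le2^k}\E\|\chi_k^\perp U^n\chi_{k+1}\|_2^2,\qquad
d_k=\max_{|n|\le2^k}\E\|\chi_k(U^n-\widetilde U^n)\chi_k\|_1 .
\]
By \eqref{eq:stationary}, $\ell_k\lesssim L^2\max_{|n|\le2^k}P_n(4w)$. Averaging Lemma \ref{lem:triangle} over $2\cdot2^k\le j<3\cdot2^k$ gives
\[
\ell_k\lesssim L^22^{-k}\sum_{2^k\le j\le2^{k+2}}P_j(w).
\]
Lemma \ref{lem:parseval} then yields
\begin{equation}\label{eq:leak}
\sum_{k=0}^m2^{-k}\ell_k\lesssim L^2w^{-2}\EE(w).
\end{equation}

We have $d_0=0$, because $\chi_0U=\chi_0\widetilde U$. If $|n|\le2^{k+1}$, write $n=n_1+n_2$ with $|n_1|,|n_2|\le2^k$. Then
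\begin{align*}
U^n-\widetilde U^n={}&(U^{n_1}-\widetilde U^{n_1})\chi_kU^{n_2}+\widetilde U^{n_1}\chi_k(U^{n_2}-\widetilde U^{n_2})\\
&+U^{n_1}\chi_k^\perp U^{n_2}-\widetilde U^{n_1}\chi_k^\perp\widetilde U^{n_2}.
\end{align*}
Multiply on both sides by $\chi_{k+1}$. Each of the first two terms has mean trace norm at most $d_k$. Each of the last two has mean trace norm at most $\ell_k$, by the Cauchy--Schwarz inequality and the fact that $\widetilde U$ has the law of $U$. Thus $d_{k+1}\le2d_k+2\ell_k$, and \eqref{eq:leak} implies
\begin{equation}\label{eq:dk}
d_k+\ell_k\lesssim2^kL^2w^{-2}\EE(w),\qquad 0\le k\le m.
\end{equation}

Now let $\chi$ be the indicator of $B_L(0)$, and let $2^{k-1}<|n|\le2^k$ with $k\le m$. By unitarity,
\[
\|(U^n-\widetilde U^n)\chi\|_2^2=2\,\mathrm{Re}\Tr\big(\chi U^{-n}(\chi_k+\chi_k^\perp)(U^n-\widetilde U^n)\chi\big).
\]
The mean of the right side is at most $2d_k+4\ell_k$, which is $\lesssim|n|L^2w^{-2}\EE(w)$ by \eqref{eq:dk}. For $|n|>2^m$ we use the trivial bound $\lesssim L^2$. Lemma \ref{lem:parseval} gives
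\[
\sum_{x\in B_L(0)}v(x,\Omega)\lesssim L^2\big(m\,w^{-2}\EE(w)+L^{-3}\big).
\]
Each term on the left is at least $v(\Lambda)$, since $\Omega\subset B_\Lambda(x)$. The lemma follows.
\end{proof}

\section{Proof of the regularity result}\label{sec:proof}

Throughout this section $\varphi=\pi/4$.

\subsection{Test functions}

Identify $\R^2$ with $\C$. Fix a smooth, real, radial function $\beta$ with $\beta(0)>0$ and $\beta(\zeta)=0$ for $|\zeta|\ge1$. For $a\in\R^2$ and $\rho\ge1$, define a smooth field of unit vectors in $\C^2$ by
\begin{equation}\label{eq:u}
u(x)=\frac{(\zeta,\beta(\zeta))}{\sqrt{|\zeta|^2+\beta(\zeta)^2}},\qquad \zeta=e^{-i\pi/4}\,\frac{x-a}{\rho}.
\end{equation}
Let $p(x)=u(x)u(x)^*$ be the projection onto $u(x)$. Outside $B_\rho(a)$ it equals $p_0=\mathrm{diag}(1,0)$, and its Lipschitz constant is at most $K/\rho$ for an absolute constant $K\ge1$.

Put $h(y,x)=u(y)^*u(x)$. For a bounded operator $Y$ on $\ell^2(\Z^2)$, define
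\[
Y^u(y,x)=h(y,x)Y(y,x).
\]
Equivalently, $Y^u=V^*YV$, where $V\delta_x=\delta_x\otimes u(x)$ is an isometry with $VV^*=p$. If $Y$ is self--adjoint and $W=e^{iY}$, then
\begin{equation}\label{eq:calculus}
\|e^{-iY^u}-(W^*)^u\|\le\|[Y,p]\|,\qquad\|W^u(W^*)^u-1\|\le\|[Y,p]\|^2 .
\end{equation}
Indeed, the derivative of $e^{itY^u}V^*e^{-itY}V$ is $-ie^{itY^u}V^*Y(1-p)e^{-itY}V$, which gives the first bound. The second follows from $1-W^u(W^*)^u=V^*W(1-p)W^*V$ and $\|[W,p]\|\le\|[Y,p]\|$.

We test the identity $Ue^{-iA}=1$ against $u$, by forming the operator
\[
Z=Z(a,\rho)=U^u\,e^{-iA^u}.
\]
By \eqref{eq:calculus},
\begin{equation}\label{eq:Zsmall}
\|Z-1\|\le\|[A,p]\|+\|[A,p]\|^2 .
\end{equation}

Multiplying each vector $u(x)$ by a unimodular constant conjugates every $Y^u$, and hence $Z$, by one diagonal unitary. We may therefore replace $u(x)$ by $(1,0)$ at all sites outside a finite set $F\supset B_\rho(a)\cap\Z^2$. We then say that $u$ is \textit{normalized off $F$}. In that case $Y^u-Y$ has rank at most $2\#F$ and zero diagonal. For self--adjoint $Y$ we have
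\begin{equation}\label{eq:duhamel}
\frac{d}{dt}\,e^{itY}e^{-itY^u}=ie^{itY}(Y-Y^u)e^{-itY^u}.
\end{equation}
It follows that $e^{iY}e^{-iY^u}-1$ is trace class, and that
\begin{equation}\label{eq:detone}
\det\big(e^{iY}e^{-iY^u}\big)=e^{i\Tr(Y-Y^u)}=1 .
\end{equation}

\subsection{The topological obstruction}

\begin{lemma}\label{lem:det}
The operator $Z-1$ is trace class. There exists an absolute constant $\rho_*\ge10$ such that $\mathrm{Re}\det Z<0$ for all $\rho\ge\rho_*$, all centers $a$, and all phases $D$.
\end{lemma}

\begin{proof}
Normalize $u$ off $B_\rho(a)$. Since $U^u=DS^u$, we have
\[
Z=\big(DS^uS^{-1}D^{-1}\big)\big(e^{iA}e^{-iA^u}\big).
\]
Hence $Z-1$ is trace class and, by \eqref{eq:detone}, $\det Z=\det(S^uS^{-1})$. This determinant is a product over nodes. With the labels \eqref{eq:node}, the factor of a node $Q$ is
\[
\tfrac12\big(h(y,x)h(y',x')+h(y',x)h(y,x')\big)=h(y,x)h(y',x')\,\frac{1+\kappa_Q}{2},
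\]
where
\[
\kappa_Q=\frac{h(y',x)h(y,x')}{h(y,x)h(y',x')}.
\]
For any unit lattice square $Q$, let $H_Q$ be the product of $h(x_{j+1},x_j)$ over the four counterclockwise steps $x_j\to x_{j+1}$ around $Q$. The factors $h(y,x)h(y',x')$ run over all steps of $\pi_+$. Therefore
\begin{equation}\label{eq:product}
\det Z=\prod_{Q\text{ positive}}H_Q\ \prod_{Q\text{ node}}\frac{1+\kappa_Q}{2}.
\end{equation}
Also, $\kappa_Q$ is a positive multiple of $H_Q$, because $x,y',x',y$ is the counterclockwise order.

The numbers $H_Q$ and $\kappa_Q$ do not depend on the normalization of $u$, so we may compute them from the smooth field \eqref{eq:u}. They equal $1$ except for the $O(\rho^2)$ squares which meet $B_\rho(a)$. Consider the real one--form $\alpha=iu^*du$. For neighboring corners $x,y$ of such a square,
\[
|h(y,x)|=1+O(\rho^{-2}),\qquad\arg h(y,x)=\int_x^y\alpha+O(\rho^{-3}).
\]
For the second estimate, expand about the midpoint of the edge: both sides are odd in $y-x$, and they agree to first order. By Stokes' theorem, $\arg H_Q=\int_Qd\alpha+O(\rho^{-3})$. In particular $\kappa_Q=1+O(\rho^{-2})$, and so
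\[
\arg\frac{1+\kappa_Q}2=\frac12\int_Qd\alpha+O(\rho^{-3}).
\]
The form $d\alpha$ is a rescaling of a fixed smooth form supported in the closed unit disc. On the boundary circle $u=(e^{i\vartheta},0)$ and $\alpha=-d\vartheta$, so $\int_{\R^2}d\alpha=-2\pi$. The positive squares form a periodic family of density $1/4$, and the nodes form one of density $1/2$. Comparing Riemann sums with the integral, we see from \eqref{eq:product} that $\det Z\ne0$ and that, modulo $2\pi$,
\[
\arg\det Z=-2\pi\Big(\frac14+\frac12\cdot\frac12\Big)+O(\rho^{-1})=-\pi+O(\rho^{-1}).\qedhere
\]
\end{proof}

\subsection{The local sign}

Let $\rho\ge\rho_*$. If $\|Z-1\|<1$, define $\log Z$ by its power series and put
\[
\sigma(a,\rho;U)=\mathrm{sign}\big(\mathrm{Im}\Tr\log Z\big).
\]
Otherwise put $\sigma(a,\rho;U)=0$. Since $e^{\Tr\log Z}=\det Z$, Lemma \ref{lem:det} shows that $\sigma=\pm1$ in the first case.

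We will use the following observation twice. Let $Z_s$ be a path, continuous in the trace norm, with $Z_s-1$ trace class, $\|Z_s-1\|<1$ and $\mathrm{Re}\det Z_s<0$. Then $\mathrm{Im}\Tr\log Z_s$ is continuous and never zero, so its sign is constant.

\begin{lemma}\label{lem:sign}
Let $\gamma=1/100$, and suppose that all radii below are at least $\rho_*$.
\begin{itemize}
\item[i.] If $\|[A,p]\|\le\gamma$ at every point of a continuous path of parameters $(a,\rho)$, then $\sigma(a,\rho;U)$ is constant and nonzero along the path.
\item[ii.] Let $\Omega\supset B_{2\rho}(a)\cap\Z^2$. Let $\psi$ equal $1$ on $B_\rho(a)$, vanish outside $B_{2\rho}(a)$, and be linear in $|x-a|$ in between. If
\[
\|[A,p]\|\le\gamma,\qquad\|[A,\psi]\|\le\gamma,\qquad\|(A-A_\Omega)\chi_{B_{2\rho}(a)}\|\le\gamma,
\]
then $\sigma(a,\rho;U_\Omega)=\sigma(a,\rho;U)$.
\item[iii.] If $a$ lies on the line $x_1-x_2=1$, then $\E\,\sigma(a,\rho;U)=0$.
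\end{itemize}
\end{lemma}

\begin{proof}
For part (i), normalize $u$ off one finite set which contains the lattice points of all the discs along the path. Then $U^u-U$ and $A^u-A$ have bounded rank and vary continuously in norm. By \eqref{eq:duhamel}, $Z$ varies continuously in the trace norm. The claim follows from \eqref{eq:Zsmall}, Lemma \ref{lem:det} and the observation above.

For part (ii), normalize $u$ off $B_\rho(a)$ and put $\chi=\chi_{B_\rho(a)}$. For $0\le s\le1$, let
\[
A_s=(1-s)A+sA_\Omega,\qquad W_s=e^{iA_s},\qquad Z_s=U^uU^{-1}\,W_s\,e^{-iA_s^u}.
\]
The operator $U^uU^{-1}=DS^uS^{-1}D^{-1}$ involves only phases in $B_{\rho+2}(a)$, so it is unchanged when $U$ is replaced by $U_\Omega$. Thus $Z_0$ and $Z_1$ are the operators $Z$ that belong to $U$ and $U_\Omega$. By \eqref{eq:duhamel} and \eqref{eq:detone}, the path $Z_s$ is continuous in the trace norm and has constant determinant. It remains to check that $\|Z_s-1\|<1$.

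Since $p-p_0$ is supported in $B_\rho(a)$ and has norm at most $1$, we have $\|[A_s,p]\|\le3\gamma$. Next, $(1-\psi)e^{itA}\chi=[e^{itA},\psi]\chi$ has norm at most $\gamma$ for $0\le t\le1$. Duhamel's formula therefore gives
\[
\|(W_s-W_0)\chi\|\le\int_0^1\big\|(A_\Omega-A)\big(\psi+(1-\psi)\big)e^{itA}\chi\big\|\,dt\le\gamma+2\pi\gamma\le8\gamma .
\]
Write $u=(u_1,u_2)=(1+f_1,f_2)$. The functions $f_1,f_2$ are supported in $B_\rho(a)$ and are bounded by $2$ and $1$ respectively. We have
\[
W_s(W_s^*)^u=\sum_{j=1}^2W_s\overline{u_j}W_s^*u_j=u_1+\sum_{j=1}^2W_s\overline{f_j}W_s^*u_j,
\]
and hence
\[
\|W_s(W_s^*)^u-W_0(W_0^*)^u\|\le6\|(W_s-W_0)\chi\|\le48\gamma.
\]
By \eqref{eq:calculus}, $\|Z_s-Z_0\|\le3\gamma+\gamma+48\gamma$. Together with \eqref{eq:Zsmall}, this gives $\|Z_s-1\|\le54\gamma<1$.

For part (iii), let $\iota(x_1,x_2)=(x_2+1,x_1-1)$ be the reflection in the given line. It interchanges positive and negative squares and reverses orientation, so $\iota\pi_\pm\iota=\pi_\mp$. Let $J$ be the antiunitary involution $(Jf)(x)=\overline{f(\iota x)}$. Then
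\[
JSJ=\frac{S_--iS_+}{\sqrt2}=-iS.
\]
Thus $JUJ$ is the network with phases $-i\overline{D(\iota x)}$, and it has the same law as $U$. Almost surely $-1$ is not an eigenvalue of $U$, and then $\arg(JUJ)=-JAJ$. The field \eqref{eq:u} satisfies $u(\iota x)=\overline{u(x)}$, which implies $(JYJ)^u=JY^uJ$ for every $Y$. Hence the operator $Z$ that belongs to $JUJ$ is $JZJ$. Conjugation by $J$ preserves $\|Z-1\|$ and replaces $\Tr\log Z$ by its complex conjugate. Therefore $\sigma(a,\rho;JUJ)=-\sigma(a,\rho;U)$ almost surely.
\end{proof}

\subsection{A proof for Theorem \ref{thm:BL}}

We show that if the sum in \eqref{eq:BL} were small, then the signs at two distant points would usually agree, although they are nearly independent and have mean zero.

\begin{proof}
Fix a dyadic $\eta\le\gamma$ so small that the bound in Lemma \ref{lem:comm} is at most $\gamma$, for the constant $K$ chosen after \eqref{eq:u}. This $\eta$ is an absolute constant. Given a large $R$, choose dyadic numbers $\rho_0$, $w$ and $\Lambda$ with
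\[
R\le\eta\rho_0<2R,\qquad R\log R\le w<2R\log R,\qquad (\log R)^4\le\Lambda/\rho_0<2(\log R)^4 .
\]
Denote the sum in \eqref{eq:BL} by $\Sigma$. It contains the term $\EE(w)$, as well as the terms $\EE(\eta\rho)$ for all dyadic $\rho\in[\rho_0,\Lambda]$.

Take points $a,a'$ on the line $x_1-x_2=1$ with $|a-a'|=3\Lambda$, and let $\Omega,\Omega'$ be the sets of lattice points in $B_\Lambda(a)$ and $B_\Lambda(a')$. Construct $U_\Omega$ and $U_{\Omega'}$ from two independent copies of the phases. Since $\Omega\cap\Omega'=\emptyset$, these two operators are independent, and each has the law of $U$. By part (iii) of Lemma \ref{lem:sign},
\begin{equation}\label{eq:uncorrelated}
\E\big[\sigma(a,\rho_0;U_\Omega)\,\sigma(a',\rho_0;U_{\Omega'})\big]=0 .
\end{equation}

Let $G$ be the event that $G(a,\rho)$ and $G(a',\rho)$ hold for every dyadic $\rho\in[\rho_0,\Lambda]$, and that
\begin{equation}\label{eq:close}
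\|(A-A_\Omega)\chi_{B_{2\rho_0}(a)}\|_2\le\gamma,\qquad\|(A-A_{\Omega'})\chi_{B_{2\rho_0}(a')}\|_2\le\gamma .
\end{equation}
Consider the path of parameters made of the three segments
\[
(a,\rho_0)\longrightarrow(a,\Lambda)\longrightarrow(a',\Lambda)\longrightarrow(a',\rho_0).
\]
On $G$, Lemma \ref{lem:comm} gives $\|[A,p]\|\le\gamma$ along the whole path. Indeed, $G(a,\rho)$ covers the radii in $[\rho,2\rho]$ at the center $a$, the same holds at $a'$, and $G(a,\Lambda)$ covers the middle segment. The lemma also gives $\|[A,\psi]\|\le\gamma$ at the two endpoints. Parts (i) and (ii) of Lemma \ref{lem:sign} show that, on $G$,
\[
\sigma(a,\rho_0;U_\Omega)=\sigma(a,\rho_0;U)=\sigma(a',\rho_0;U)=\sigma(a',\rho_0;U_{\Omega'})\ne0 .
\]
The left side of \eqref{eq:uncorrelated} is therefore at least $\P(G)-\P(G^c)$, and so $\P(G^c)\ge1/2$.

We now bound $\P(G^c)$ from above. If $x\in B_{2\rho_0}(a)$, then $B_{\Lambda/2}(x)\subset B_\Lambda(a)$, so $v(x,\Omega)\le v(\Lambda/2)$. The same holds at $a'$. By Markov's inequality and Lemma \ref{lem:local}, the probability that \eqref{eq:close} fails is
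\[
\lesssim\rho_0^2\,v(\Lambda/2)\lesssim R^2\Big(\frac{\log R}{(R\log R)^2}\,\EE(w)+R^{-3}\Big)\lesssim\Sigma+R^{-1}.
\]
By \eqref{eq:markov}, the probability that one of the events $G(a,\rho)$, $G(a',\rho)$ fails is $\lesssim\Sigma$. Hence
\[
1\lesssim\Sigma+R^{-1},
\]
which proves \eqref{eq:BL}. The tails of a convergent series tend to zero, so $\sum_j\EE(2^j)$ diverges and $\|A\|_{\dot H^1}=\infty$.
\end{proof}

\section{Applications to transport: moments}\label{sec:moments}

In this section $\varphi=\pi/4$. For large $T$, the interval $[T,T^{5/4}]$ contains $\gtrsim\log T/\log\log T$ disjoint intervals of the form $[R,R(\log R)^5]$. Theorem \ref{thm:BL} therefore gives
\begin{equation}\label{eq:many}
\sum_{T\le2^j\le T^{5/4}}\EE(2^j)\gtrsim\frac{\log T}{\log\log T}.
\end{equation}
We will also use the elementary bound
\begin{equation}\label{eq:layer}
\sum_{j\ge0}2^{jq}P_n(2^j)\le2M_q(n),\qquad q\ge1 .
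\end{equation}

\subsection{A proof for Theorem \ref{thm:msd}}

\begin{proof}
By Lemma \ref{lem:parseval}, the left side of \eqref{eq:many} equals
\[
2\sum_{n\ge T}\frac1{n^2}\sum_{T\le2^j\le T^{5/4}}4^jP_n(2^j).
\]
For $n\le T^3$, the inner sum is at most $2M_2(n)$, by \eqref{eq:layer}. For $n>T^3$ it is at most $2T^{5/2}$, so these values of $n$ contribute $O(T^{-1/2})$ in total. This proves the first assertion. The second follows because $\sum_{T\le n\le T^3}1/n\le3\log T$.
\end{proof}

\subsection{Proofs for Theorem \ref{thm:moments} and Corollary \ref{cor:eigen}}

Put $\overline P_N(w)=N^{-1}\sum_{n=1}^NP_n(w)$. For $1\le n\le N/2$, averaging Lemma \ref{lem:triangle} over $1\le j\le N/2$ gives $P_n(4w)\lesssim\overline P_N(w)$. Insert this into Lemma \ref{lem:parseval}, and use $P_n\le1$ for $n>N/2$. We obtain
\begin{equation}\label{eq:average}
\EE(4w)\lesssim w\,\overline P_N(w)+\frac{w^2}{N},\qquad w\ge1 .
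\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Sum \eqref{eq:average} over all dyadic $w$ with $1\le w\le\sqrt N$. The terms $w^2/N$ contribute $O(1)$. The bound for $M_1$ follows from \eqref{eq:layer} and from \eqref{eq:many} with $T=N^{1/3}$.

For $q>1$, put $R=\sqrt N/(\log N)^6$ and sum \eqref{eq:average} over the dyadic $w$ with $R\le4w\le R(\log R)^5$. The terms $w^2/N$ now contribute $o(1)$, so Theorem \ref{thm:BL} gives $\sum_ww\overline P_N(w)\gtrsim1$. Hence $\sum_ww^q\overline P_N(w)\gtrsim(R/4)^{q-1}$, and \eqref{eq:layer} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eigen}]
Put $\mu(y)=\E\sum_\lambda|E_\lambda(y,0)|^2$. Since the spectrum is pure point, $\mu$ is a probability measure on $\Z^2$. By Wiener's theorem, the Ces\`aro means of $\E|U^n(y,0)|^2$ converge to $\mu(y)$ for each $y$. Thus $\overline P_N(w)\to\mu(\{|y|\ge w\})$, and \eqref{eq:average} gives $\EE(4w)\lesssim w\,\mu(\{|y|\ge w\})$. Summing over dyadic $w\ge1$ and using Theorem \ref{thm:BL}, we conclude that $\sum_y|y|\mu(y)=\infty$.
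\end{proof}

\section{Applications to transport: the localization length}\label{sec:length}

\subsection{A uniform tail bound}

The definition of $\xi(\varphi)$ allows a prefactor which depends on $\varphi$ in an arbitrary way. We first remove this dependence.

\begin{lemma}\label{lem:bridge}
For every $\varphi$, every $n\ge1$ and every $r\ge12$,
\[
P_n(r)\lesssim n^5e^{-r/(4\xi(\varphi))}.
\]
\end{lemma}

\begin{proof}
Choose an even integer $L$ with $r/4\le L\le r/2-1$. For $m\ge1$, the amplitude for crossing the strip $0<x_1<L$ in exactly $m$ steps is
\[
t_m=\chi_{\{x_1=L\}}\,U\big(\chi_{\{0<x_1<L\}}U\big)^{m-1}\chi_{\{x_1=0\}}.
\]
Horizontal steps of the network go to the right on even rows and to the left on odd rows. Hence $t_m(y,x)=0$ unless $x,y\in2\Z^2$. By translation invariance, $b_m:=\E\|t_m\delta_x\|^2$ is the same for all $x\in\{0\}\times2\Z$. We claim that
\begin{equation}\label{eq:bridge}
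b_m\le e^{-L/\xi(\varphi)}.
\end{equation}

Fix $k\ge1$ and expand $U^{km}(y,0)$, for $y_1=kL$, as a sum over paths. Each path contributes a deterministic coefficient times a monomial in the phases, whose exponents count the visits to each site at positive times. Distinct monomials are orthogonal. Consider the paths which, for each $1\le j\le k$, visit the column $x_1=jL$ exactly once and the strip $(j-1)L<x_1\le jL$ exactly $m$ times. This is a condition on the exponents alone, so discarding all other paths can only decrease the mean square. The remaining paths sum to $(t_m^{(k)}\cdots t_m^{(1)})(y,0)$, where $t_m^{(j)}$ is the analogue of $t_m$ for the $j$th strip.

The operators $t_m^{(j)}$ are independent. An entry $t_m^{(j)}(y,x)$ contains the factor $D(y)$ once, and no other phase from the column of $y$. So the cross terms between different intermediate sites have mean zero, and
\[
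P_{km}(kL)\ge\E\|t_m^{(k)}\cdots t_m^{(1)}\delta_0\|^2=b_m^k .
\]
Letting $k\to\infty$ proves \eqref{eq:bridge}.

If $|y|\ge r$, then one of the four numbers $\pm y_1,\pm y_2$ is at least $L+1$. Using quarter turns about $(-\frac12,-\frac12)$, we obtain
\[
P_n(r)\le\sum_{z\in\{-1,0\}^2}\E\|\chi_{\{x_1\ge L\}}U^n\delta_z\|^2 .
\]
Split a path from $z$ to $\{x_1\ge L\}$ at the first time $j$ at which it lies in the column $x_1=L$, and at the last time $i<j$ at which it lies in the column $x_1=0$. This gives
\[
\chi_{\{x_1\ge L\}}U^n\delta_z=\chi_{\{x_1\ge L\}}\sum_{0\le i<j\le n}U^{n-j}\,t_{j-i}\,\big(\chi_{\{x_1<L\}}U\big)^i\delta_z .
\]
The vector $(\chi_{\{x_1<L\}}U)^i\delta_z$ has norm at most $1$ and is supported in $B_{n+2}(0)$. The mean square norm of each term is thus at most $\E\|t_{j-i}\chi_{B_{n+2}(0)}\|_2^2\lesssim n\,b_{j-i}$. There are at most $n^2$ terms, so the lemma follows from \eqref{eq:bridge}.
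\end{proof}

\subsection{A proof for Theorem \ref{thm:xi}}

\begin{proof}
Let $\varepsilon=|\varphi-\pi/4|$ and $\xi=\xi(\varphi)$, and indicate the parameter by a superscript. Build the networks with parameters $\varphi$ and $\pi/4$ from the same phases. By \eqref{eq:block} they differ in norm by at most $\varepsilon$, so their $n$th powers differ by at most $\min(2,n\varepsilon)$. Therefore
\[
P_n^{\pi/4}(r)\le2P_n^\varphi(r)+2\min(4,n^2\varepsilon^2).
\]
Insert this into Lemma \ref{lem:parseval}. Use Lemma \ref{lem:bridge} for $n\le r^3$, and the bound $P^\varphi_n\le1$ for $n>r^3$. For $r\ge12$ we get
\[
\EE^{\pi/4}(r)\lesssim r^{14}e^{-r/(4\xi)}+r^{-1}+\varepsilon r^2 .
\]
Theorem \ref{thm:BL} now implies that, for all large $R$,
\begin{equation}\label{eq:final}
1\lesssim R^{15}e^{-R/(4\xi)}+R^{-1}+\varepsilon R^2(\log R)^{10}.
\end{equation}
If $\varepsilon=0$, letting $R\to\infty$ shows that $\xi=\infty$. If $\varepsilon>0$ is small, take $R=\varepsilon^{-1/2}(\log(1/\varepsilon))^{-6}$. The last two terms in \eqref{eq:final} then tend to zero with $\varepsilon$. Hence $R/(4\xi)\le16\log R$, which is the required bound.
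\end{proof}

\section{Further directions of study and open problems}\label{open}\label{sec:open}

The following parts of the conjectured picture are not settled by our results.

\begin{itemize}
\item[1.] Is $M_2(n)\asymp n$ for all $n$ at the self--dual point? The factor $\log\log n$ in Theorem \ref{thm:msd} is the number of dyadic scales in \eqref{eq:BL}, and it is caused by the logarithmic losses in Lemma \ref{lem:local}. Our method gives no upper bound.

\item[2.] Is $\xi(\varphi)$ finite for every $\varphi\ne\pi/4$? Together with Theorem \ref{thm:xi}, this would show that the transition takes place at a single point. It would also be interesting to improve the exponent $1/2$ in that theorem, which comes from a norm bound on the perturbation.

\item[3.] The numerical work in \cite{CC} and the results in \cite{ABJ1} concern the smallest Lyapunov exponent on a cylinder. At $\varphi=\pi/4$ its reciprocal is expected to grow linearly with the circumference. This is a statement about typical amplitudes, while our estimates concern mean squares.
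\end{itemize}

\end{document}
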